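# The KPZ exponents for bricklayers' processes and general one-dimensional conservative particle systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider finite-range conservative particle systems on $\mathbb Z$ with a log-concave product invariant measure, under moment and irreducibility conditions. We prove that the variance of the stationary current across a characteristic is $O(t^{2/3})$, and that it is of exact order $t^{2/3}$ whenever the flux has nonzero second derivative. Neither integrability nor attractiveness is assumed. For attractive systems the second class particle fluctuates on the scale $t^{2/3}$ and the diffusivity is of order $t^{1/3}$. This proves the predicted Kardar–Parisi–Zhang exponents for bricklayers' and zero range processes with general monotone rates, and for speed-change lattice gases with Bernoulli invariant measures.

## 1. Introduction

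In the bricklayers' process, a wall with heights $h_x$ and increments $\eta_x=h_{x-1}-h_x$ gains a brick at $x$ at rate $r(\eta_x)+r(-\eta_{x+1})$, where $r(z)r(1-z)=1$. Balázs [4] showed that product shock measures perform random walks when $r$ is exponential. He also showed that this structure fails for every other $r$, but expected the other models to behave in qualitatively the same way.

The same gap between special and general rates affects the central prediction about these systems [10, 16]. If the flux $H$ satisfies $H''(\rho)\ne0$, heights should fluctuate by $t^{1/3}$ along a characteristic, and disturbances should spread over distance $t^{2/3}$. The best previous results known to me are the following.

- **Integrable models.** The exponents and limit laws are known for TASEP [14, 20] and nearest-neighbor ASEP [9, 1, 2], among other solvable models.
- **Comparison with TASEP.** For finite-range exclusion with constant jump rates, Quastel and Valkó [22] proved that the diffusivity is $O(t^{1/3})$, with a matching lower bound in the Laplace transform sense. See also Quastel and Sarkar [21] on convergence to the KPZ fixed point.
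- **Microscopic concavity.** Balázs, Komjáthy and Seppäläinen [5] reduced the problem for attractive nearest-neighbor models to a coupling hypothesis. It has been verified for ASEP, for totally asymmetric zero range processes with concave rates whose slope decays exponentially [5], and for the exponential bricklayers' process [6]. The last proof uses the random walking shocks. Landon, Noack and Sosoe [17] obtained the variance exponent for a class of interacting diffusions with convex potentials.
- **General lattice gases.** For speed-change exclusion processes with Bernoulli invariant measures, the diffusivity was only known to lie between $t^{1/4}$ and $t^{1/2}$, in the Laplace transform sense [23].

We obtain the sharp orders, at every large time, with no coupling hypothesis and no input from a solvable model. We do not identify limit laws.

### 1.1 The models

Let $\mathbb I\subset\mathbb Z$ be an interval, finite or infinite, with at least two points. A *height function* is $h\in\mathbb Z^{\mathbb Z}$ with $\eta_x=h_{x-1}-h_x\in\mathbb I$ for all $x$. Put $(\tau_x\eta)_y=\eta_{x+y}$.

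Fix an integer $K$ and finitely many shapes $m:\mathbb Z\to\mathbb Z$, supported in $(-K,K)$, with $|m|\le K$. The *move* $e=(m,x)$ replaces $h$ by $h^e=h+m(\cdot-x)$. It occurs at rate $c_e(\eta)=c_m(\tau_x\eta)$. Here $c_m$ depends only on $(\eta_y)_{-K<y\le K}$, and $c_e=0$ if $h^e$ is not a height function. Write
$$\nabla_ef=f(h^e)-f(h),\qquad L=\sum_e c_e\nabla_e .$$

Let $\mu$ be a strictly positive probability on $\mathbb I$ with mean $\rho$ and variance $\chi$, and let $\nu=\mu^{\otimes\mathbb Z}$. Put $\mathcal E_e(f)=E_\nu[c_e(\nabla_ef)^2]$. For a function $\phi$ attached to the move $e$, define $\phi^\dagger$ by $E_\nu[\phi(\eta) f(\eta^e)]=E_\nu[\phi^\dagger f]$. Thus $c_e^\dagger$ is the time-reversed rate. We assume:

**(A1)** $\mu$ is log-concave, and $E_\nu Lf=0$ for all bounded local $f(\eta)$.

**(A2)** The rates $c_e$ and $c_e^\dagger$ have all moments under $\nu$.

**(A3)** Let $\partial_yf$ be the change of $f$ when $h_y$ is raised by one, or $0$ if this is not allowed. There is $w=w(\eta_0,\eta_1)>0$ with $E_\nu w^3<\infty$ such that, for bounded measurable $f(\eta)$,
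$$E_\nu[w^{-1}(\partial_0f)^2]\le\sum_{m,\ |x|\le K}\mathcal E_{(m,x)}(f).$$

A *stationary process* is a spatially homogeneous process $h(t)$ with $\eta(t)\sim\nu$ that evolves by these moves, no two at once. The counting process $N_e$ of the move $e$ has intensity $c_e(\eta(s))$ forward in time and $c_e^\dagger(\eta(s))$ backward in time. For a stationary strong Markov process the backward property follows from the forward one. These properties hold for the standard constructions [18, 3, 7], and we use nothing else about the process.

Let $\mu_\theta(z)\propto e^{\theta z}\mu(z)$, with mean $\rho_\theta$. This is defined for small $\theta$, since $\mu$ has exponential tails. The flux is the analytic function $H(\rho_\theta)=E_{\mu_\theta^{\otimes\mathbb Z}}[Lh_0]$. Set
$$V=H'(\rho),\qquad \gamma=H(\rho)-V\rho,\qquad Y_x(t)=h_{x+\lfloor Vt\rfloor}(t)-h_x(0)-\gamma t .$$
Then $Y_0(t)$ is the current across the characteristic, centered so that $|EY_0(t)|\le|\rho|$. The bulk diffusivity is
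$$D(t)=\frac1{\chi t}\limsup_{n\to\infty}\frac1n\operatorname{Var}\sum_{x=1}^nY_x(t).$$

### 1.2 Results

**Theorem 1.** *Consider a stationary process satisfying (A1)–(A3).*

*(i) For $t\ge1$, $\operatorname{Var}Y_0(t)\le Ct^{2/3}$ and $D(t)\le Ct^{1/3}$.*

*(ii) If $H''(\rho)\neq0$, then $E|Y_0(t)|\ge ct^{1/3}$ for some $c>0$ and all large $t$. In particular $\operatorname{Var}Y_0(t)\asymp t^{2/3}$.*

For an attractive process, let $Q(t)$ be the position of a second class particle started at the origin. We use the standard initial law of [8], for which $\chi P(Q(t)=x)=\operatorname{Cov}(\eta_x(t),\eta_0(0))$.

**Corollary 2.** *If in addition the process is attractive and $H''(\rho)\ne0$, then as $t\to\infty$,*
$$E|Q(t)-Vt|^p\asymp t^{2p/3}\quad(0<p\le2),\qquad D(t)\asymp t^{1/3}.$$

### 1.3 Examples

*Bricklayers.* Let $r$ be nondecreasing, nonconstant and of at most exponential growth; the process is constructed in [7]. Since $\mu(z)/\mu(z-1)=e^\theta/r(z)$, the measure is log-concave. Either $r$ is bounded or $\mu$ has superexponential tails. This gives (A2), and (A3) with $w=1/r(\eta_0)$. The flux $2\cosh\theta(\rho)$ is analytic and not affine. So **every such bricklayers' process has the KPZ exponents** at every density outside the discrete set $\{H''=0\}$.

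*Zero range.* The same check applies to nondecreasing rates of at most exponential growth. Any irreducible finite-range jump law with nonzero mean is allowed, provided the process exists. For (A3), move one particle along a bounded path of allowed jumps. The flux is affine only for independent particles.

*The deposition models of [5].* Their deposition rate is $p(y,z)=s(y,z+1)f(y)$, with $s$ symmetric and $f$ nondecreasing. After a reflection we may assume $p\not\equiv0$. Their standing assumptions give (A1) and (A2). Attractiveness gives $p(y,z)\ge p(1,0)f(y\wedge1)/f(z_++1)$ for allowed moves. Hence (A3) holds with $w=1/p$ when $|\log f|$ grows at most linearly. For these models microscopic concavity is no longer needed.

*Lattice gases.* The theorem covers every finite-range exclusion process, attractive or not, that preserves a Bernoulli measure and in which each nearest-neighbor exchange has positive rate in at least one direction.

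### 1.4 The idea

We study $g(h)=E_b\max_y(h_y+b_y)$, where $b$ is an independent interface equipped with the mirror image of the dynamics. Moving $h$ and moving $b$ have almost the same effect on the maximum. The difference changes sign when $h$ and $b$ are reflected and exchanged on a short interval near the maximizer. It is therefore a local divergence, and martingales control its time integral. Its size is governed by the chance that two independent copies of $b$ give the same maximizer. This is a survival probability in a wedge of angle $2\pi/3$, and the wedge exponent $3/2$ becomes the dynamical exponent.

The form of $g$ is suggested by the skew time reversal of TASEP [20] and by the variance formula and corrector for the periodic KPZ equation [13, 15]. The same wedge appears in [13]. To confine the maximizer we give $b$ a two-density product law whose discontinuity performs a random walk, as in [4]. The main new step is the reflection argument of Section 5, which works for general rates.

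## 2. The test function

Constants depend only on the model and $\mu$. Let $\ell$ be a large integer, and put
$$\delta=\ell^{-1/2},\qquad k=2K,\qquad \psi(x)=\delta^{3/2}(1+|x|/\ell)^{-2}.$$

For $a\in\mathbb Z$, let $P^a$ be the law of independent variables $\xi_y$, with $\xi_y\sim\mu_\delta$ for $y\le a$ and $\xi_y\sim\mu_{-\delta}$ for $y>a$. The expectation $E^a$ integrates over $\xi$ only. Let $b_y-b_{y-1}=\xi_y$, and define
$$S_y=h_y+b_y,\qquad M=\max_yS_y,\qquad g^a(h)=E^a[M-b_a],$$
$$\alpha_p=\max_{y\le p}S_y-S_p,\qquad \beta_q=\max_{y\ge q}S_y-S_q .$$
Static probabilities and norms refer to $\mathbb P=\nu\otimes P^0$. The *sites* of an interval $I=[p,q]$ are $p<y\le q$, and its length is $|I|=q-p$.

The walk $S$ has increments $\xi_y-\eta_y$, and drifts downward at a rate of order $\delta$ on both sides of $0$. The exponential supermartingale gives
$$\mathbb P\Big(\max_{|y|\ge n}S_y\ge S_0+z\Big)\le2e^{-c\delta z-c'n/\ell}\qquad(n\ge0,\ z\in\mathbb R).\tag{1}$$
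Consequently the event
$$\mathcal G_n=\Big\{S_y<\min_{|z|\le k}S_z-2K\text{ for all }|y|>n\Big\}$$
fails with probability $O(e^{-cn/\ell})$. A move at $x$ changes $M$ by at most $K$, and only on the event
$$\mathcal N_x=\Big\{\max_{|y-x|\le K}S_y\ge M-K\Big\},\qquad \mathbb P(\mathcal N_x)\lesssim e^{-c|x|/\ell}.$$
On $\mathcal G_n$, restricting the maximum to $[-n,n]$ changes neither $M$ nor its increment under any move. Letting $n\to\infty$ therefore justifies applying Dynkin's formula and generator identities to $M$ and $g^a$.

Put $F=M-b_{-k}$. For $a\ge-k$,
$$g^a=E^aF-(a+k)\rho_\delta .\tag{2}$$
Since $F$ is 1-Lipschitz in each $\xi_y$, this identity and translation give
$$|g^{a+1}-g^a+\rho|\lesssim\delta\qquad(a\in\mathbb Z).\tag{3}$$

For a random variable $X$ with spatial translates $X^{(a)}$, define the seminorm
$$\|X\|_*=\sup_nn^{-1/2}\Big\|\sum_{a=1}^n(X^{(a)}-EX)\Big\|_2 .$$
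Call $\Psi(\eta,\xi)$ *quasi-local* if, for each $n\ge\ell$, it agrees with a function of the coordinates in $[-n,n]$ outside an event of probability $O(e^{-cn/\ell})$. In that case $X=E^0\Psi$ satisfies
$$\|X\|_*\lesssim\sqrt\ell\,\sum_{i\ge0}2^{i/2}\min\big(\|X\|_2,\ \|\Psi\|_4e^{-c2^i}\big).\tag{4}$$
Indeed, let $X_i$ be the conditional expectation of $X$ given $\eta$ on $[-2^i\ell,2^i\ell]$. Resampling the other coordinates and using Hölder's inequality gives $\|X-X_i\|_2\lesssim\|\Psi\|_4e^{-c2^i}$. A function of $n$ consecutive sites satisfies $\|\cdot\|_*\le\sqrt{2n}\,\|\cdot\|_2$. Apply this to $X_0$ and to each $X_{i+1}-X_i$.

By (1) and (4),
$$\|g^0-h_0\|_2\lesssim\delta^{-1},\qquad\|g^0-h_0\|_*\lesssim\delta^{-2}.\tag{5}$$

Let $\varsigma=1$ if $V\ge0$, and $\varsigma=-1$ otherwise. The following is our main estimate.

**Proposition 3.** *There are functions $T,R\in L^2(\nu)$ with*
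$$Lg^0+|V|(g^\varsigma-g^0)-\gamma=T+R$$
*such that, writing $\bar R=\ell^{-1}\sum_{a=1}^\ell R\circ\tau_a$, the following hold.*

*(a) $\mathcal E_{(m,x)}(g^0)^{1/2}\lesssim\psi(x)$. For bounded measurable $f$,*
$$|E_\nu[Tf]|\lesssim\sum_{m,x}\psi(x)\,\mathcal E_{(m,x)}(f)^{1/2}.$$

*(b) $\|\bar R\|_2\lesssim\delta^2$ and $\|\bar R\|_*\lesssim\delta$.*

*(c) If $H''(\rho)\ne0$, there is a bounded Lipschitz function $\varphi$, independent of $\ell$, such that $f=\varphi\big(\delta(h_{3\ell}-h_{2\ell}+\rho\ell)\big)$ satisfies $|E_\nu[\bar Rf]|\ge c\delta^2$ for large $\ell$.*

We first deduce the results. Sections 4–6 prove the proposition.

## 3. Proofs of Theorem 1 and Corollary 2

### 3.1 A martingale decomposition

By (a) and the Hahn–Banach theorem, there are functions $a_e$ such that
$$E_\nu[Tf]=\sum_eE_\nu[c_ea_e\nabla_ef],\qquad E_\nu[c_ea_e^2]^{1/2}\lesssim\psi(x)\quad\text{for }e=(m,x).$$
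Thus $T=\sum_e\big((c_ea_e)^\dagger-c_ea_e\big)$, with convergence in $L^1$.

We use the forward–backward method of Lyons and Zheng [19]. The sum $\sum_e\int_0^ta_e(\eta(s-))\,dN_e(s)$ has forward compensator $\int_0^t\sum_ec_ea_e\,ds$ and backward compensator $\int_0^t\sum_e(c_ea_e)^\dagger ds$. Hence $\int_0^tT(\eta(s))\,ds$ is the difference of a forward and a backward martingale, each of variance $t\sum_eE_\nu[c_ea_e^2]$. The same construction applies to combinations of translates of $T$ with deterministic time-dependent coefficients.

Let $p_s$ be the law of $\varsigma$ times a Poisson variable of mean $|V|s$. Put $\bar g^a=\ell^{-1}\sum_{i=1}^\ell g^{a+i}$ and
$$Z_t=\sum_ap_t(a)\bar g^a(h(t))-\bar g^0(h(0))-\gamma t .$$
We have $\sum_a\dot p_s(a)\bar g^a=\sum_ap_s(a)|V|(\bar g^{a+\varsigma}-\bar g^a)$. So Dynkin's formula and Proposition 3 give
$$Z_t=\mathcal M+\mathcal M'+\int_0^t\sum_ap_s(a)\bar R(\tau_a\eta(s))\,ds,\tag{6}$$
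where $E[\mathcal M\mid\eta(0)]=0$ and $E[\mathcal M'\mid\eta(t)]=0$. Here $\mathcal M$ includes the Dynkin martingale. Since $\sum\psi^2\lesssim\delta$ and $\sum\psi\lesssim\delta^{-1/2}$, part (a) and Young's convolution inequality give
$$\|\mathcal M\|_2+\|\mathcal M'\|_2\lesssim\sqrt{t\delta},\qquad\|\mathcal M\|_*+\|\mathcal M'\|_*\lesssim\sqrt{t/\delta}.\tag{7}$$

### 3.2 Upper bounds

Under $\nu$ we have $\|h_a-h_y+\rho(a-y)\|_2=\sqrt{\chi|a-y|}$ and $\|h_a-h_y\|_*\le\sqrt\chi\,|a-y|$. Use these and (5) to compare $Y_0(t)$ with $Z_t$. Then (6), (7) and (b) give
$$\|Y_0(t)\|_2\lesssim\delta^{-1}+t^{1/4}+\sqrt{t\delta}+t\delta^2,\qquad\|Y_0(t)\|_*\lesssim\delta^{-2}+t^{1/2}+\sqrt{t/\delta}+t\delta .$$
Take $\delta\asymp t^{-1/3}$. This proves (i), and also
$$\sup_{s\le t}\|Y_0(s)\|_2\lesssim t^{1/3}\qquad(t\ge1).\tag{8}$$

### 3.3 Lower bound

Take $\ell=\lceil\varepsilon^{-2}t^{2/3}\rceil$ and $f$ as in (c). By (8) and the Lipschitz property of $\varphi$, for $s\le t$,
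$$\|f(\tau_a\eta(s))-f(\eta(0))\|_2\lesssim\delta\big(t^{1/3}+|a-Vs|^{1/2}\big).$$
Let $\mathcal I$ be the integral in (6). By (b) and stationarity,
$$E[\mathcal If(\eta(0))]=tE_\nu[\bar Rf]+O(\varepsilon t\delta^2).$$
By (c), we can fix $\varepsilon$ so small that for large $t$
$$|E[\mathcal If(\eta(0))]|\ge ct\delta^2\asymp t^{1/3}.\tag{9}$$

Suppose (ii) fails. Then $\delta Y_0(t)\to0$ in probability along a sequence $t\to\infty$. Write $v=\lfloor Vt\rfloor$.

First, $f(\eta(0))-f(\tau_v\eta(t))$ is bounded, and its absolute value is at most $C\delta(|Y_{2\ell}(t)|+|Y_{3\ell}(t)|)$. So it tends to $0$ in $L^2$. By the conditional centering of the martingales and (7),
$$E[(\mathcal M+\mathcal M')f(\eta(0))]=E\big[\mathcal M'\big(f(\eta(0))-f(\tau_v\eta(t))\big)\big]=o(t^{1/3}).\tag{10}$$

Next, the process $u\mapsto\delta(Y_{\lfloor u\ell\rfloor}(t)-Y_0(t))$ is the difference of two diffusively rescaled centered random walks. It is therefore tight, with continuous limits. It tends to zero in probability at each $u$. Hence $\delta\max_{|y|\le n\ell}|Y_y(t)|\to0$ in probability for every fixed $n$.

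With $b$ independent of the process and of law $P^0$, put
$$\Xi=\max_y\big(h_{y+v}(t)-\gamma t+b_y\big)-\max_y\big(h_y(0)+b_y\big).$$
By (1), both maxima are attained in $[-n\ell,n\ell]$ with probability $1-O(e^{-cn})$. Thus $\delta\Xi\to0$ in probability. By (1) and (8), $\delta\Xi$ is bounded in $L^2$, so $E|\Xi|=o(t^{1/3})$.

By (3), $Z_t$ is an average of translates of $E^0\Xi$, up to an error $O(1+\delta\sqrt t)$. So $E|Z_t|=o(t^{1/3})$. Together with (6) and (10), this contradicts (9). ∎

### 3.4 Proof of Corollary 2

Let $\mathcal C(x)=\operatorname{Cov}(Y_0(t),Y_x(t))$. Since $Y_{x-1}(t)-Y_x(t)=\eta_{x+v}(t)-\eta_x(0)$, for $x\ge1$ we have
$$\mathcal C(x+1)-2\mathcal C(x)+\mathcal C(x-1)=\chi P(|Q(t)-v|=x).$$
Thus $\mathcal C$ is bounded and convex on $x\ge0$, so it decreases to a limit. The limit is zero because $D(t)<\infty$. Summing twice gives $\mathcal C(x)=\chi E(|Q(t)-v|-|x|)_+$. Therefore
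$$\operatorname{Var}Y_0(t)=\chi E|Q(t)-v|,\qquad tD(t)=E|Q(t)-v|^2 .$$
(The first identity is from [8].) By Theorem 1, the first moment is at least $ct^{2/3}$ and the second is at most $Ct^{4/3}$. Hölder's inequality gives all the claims. ∎

## 4. Two static estimates

### 4.1 Survival in a wedge

The exponent in the next lemma is the usual one for walks in cones [12]. We give a direct proof that allows for the drift.

**Lemma 4.** *For $j\ge1$,*
$$E_\nu\big[P^0(\alpha_p\le j)^2\big]\lesssim j^6\delta^{3/2}(1+p_+/\ell)^{-4}.$$
*The same bound holds for $\beta_q$, with $(-q)_+$ in place of $p_+$.*

*Proof.* Use two independent copies of $\xi$ with the same $\eta$. The left side is the probability that a planar walk $X_n$, started at $0$, satisfies $X_n\le(j,j)$ for all $n$. Its steps are independent and have uniform exponential tails. They have mean $O(\delta)$ and covariance $\Sigma+O(\delta)$, where $\Sigma=\chi\begin{pmatrix}2&1\\1&2\end{pmatrix}$.

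Choose $A$ with $A\Sigma A^{\mathsf T}=\mathrm{Id}$. It maps the positive quadrant onto a wedge of angle $\arccos(-1/2)=2\pi/3$. We may take this wedge to be $\mathcal K=\{|\phi|\le\pi/3\}$ in polar coordinates $(r,\phi)$. Put
$$W_n=(r_0,0)+A\big((j,j)-X_n\big),\qquad \mathcal K_0=\mathcal K\cap\{r\ge r_0\},\qquad r_1=\epsilon/\delta,$$
where $r_0$ is a large constant and $\epsilon$ a small one. Let $\tau$ be the exit time of $W$ from $\mathcal K_0$, and $\sigma$ the first time that $|W_n|\ge r_1$. It suffices to bound $P(\tau=\infty)$.

For $z=(z_1,z_2)$ define
$$\Theta(z)=r^{3/2}\cos\tfrac{3\phi}2+r\cos\tfrac{5\phi}4+s_0r_1^{-1/2}(z_2^2-2z_1^2).$$
The last term is positive near the boundary rays of $\mathcal K$. So for a small constant $s_0>0$, on $\mathcal K\cap\{r\le2r_1\}$,
$$\Theta\ge c(r+r_1^{-1/2}r^2),\qquad\Delta\Theta\le-c(r^{-1}+r_1^{-1/2}).$$
For $z\in\mathcal K_0$ with $r<r_1$, the derivatives of $\Theta$ of order $i\le3$ are $O(r^{3/2-i})$ on the ball of radius $r^{1/4}$ about $z$. In particular $\Theta\ge cr-Cr^{3/4}>0$ on that ball.

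Let $\bar\Theta$ equal $0$ off $\mathcal K_0$, $\Theta$ on $\mathcal K_0\cap\{r<r_1\}$, and $c_0r_1^{3/2}$ on the rest of $\mathcal K_0$. For small $c_0$ we have $\bar\Theta\le\Theta$ on each of the balls above. Also $0\le\bar\Theta(z)\lesssim|z|^{3/2}$ everywhere.

Let $\zeta$ be a step of $W$. Apply Taylor's formula when $|\zeta|\le r^{1/4}$ and the tail bound otherwise. For $z\in\mathcal K_0$ with $r<r_1$, and suitable $r_0$ and $\epsilon$, this gives
$$E\bar\Theta(z+\zeta)-\bar\Theta(z)\le-c(r^{-1}+r_1^{-1/2})+C(r^{-3/2}+\delta r^{1/2})\le-c'r_1^{-1/2}.$$
Optional stopping yields $r_1^{3/2}P(\sigma<\tau)+r_1^{-1/2}E[\sigma\wedge\tau]\lesssim j^{3/2}$. Hence
$$P(\tau=\infty)\le P(\sigma<\tau)\lesssim(j\delta)^{3/2},\qquad P(\sigma\wedge\tau>\ell)\lesssim(j\delta)^{3/2}.\tag{11}$$

Fix a large constant $C_1$ and a small constant $c_1$. The lemma follows from (11) if $p\le C_1\ell$. If $p>C_1\ell$ and $j>c_1\delta p$, it is trivial. So suppose $p>C_1\ell$ and $j\le c_1\delta p$. During the first $p$ steps, each coordinate of $X$ has drift at least $c\delta$. We cover the survival event by three events.

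1. $\sigma\wedge\tau>p/2$. In each stretch of $\ell$ steps, the walk leaves the disc of radius $r_1$ with probability at least $c$, by the central limit theorem. By (11), this event has probability $O((j\delta)^{3/2}e^{-cp/\ell})$.
2. One of the first $p$ steps is larger than $c_1\delta p$. This has probability at most $Cpe^{-c\delta p}\lesssim\delta^{3/2}e^{-cp/\ell}$.
3. $\sigma<\tau$, $\sigma\le p/2$, $|W_\sigma|\le C(c_1+C_1^{-1})\delta p$, and $X_p\le(j,j)$. After time $\sigma$ the walk must then fall short of its mean by $c\delta p$. By (11) and Chernoff's bound, this has probability $O((j\delta)^{3/2}e^{-cp/\ell})$.

This proves the bound for $\alpha_p$. The proof for $\beta_q$ is the same. ∎

For an interval $I$, let $\|X\|_I$ be the mixed norm that takes first the $L^4$ norm in the variables $\eta_y$ at sites of $I$, and then the $L^2$ norm in the other variables. Note that $\|X\|_2\le\|X\|_I$. For $I=[p,q]$ put
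$$O_I=K+\sum_{p<y\le q}|\xi_y-\eta_y|,\qquad\mathcal A_I=\{\alpha_p\le O_I,\ \beta_q\le O_I\}.$$
If $[x-K,x+K]\subset I$, then $\mathcal N_x\subset\mathcal A_I$.

**Lemma 5.** *If $\Psi\ge0$ depends only on $(\eta,\xi)$ at sites of $I$, then*
$$\big\|E^0[\Psi1_{\mathcal A_I}]\big\|_I\lesssim\psi(\operatorname{dist}(0,I))\,\|\Psi O_I^8\|_4 .$$

*Proof.* By independence, the function equals
$$\sum_{j\ge1}E^0[\Psi1_{\{O_I=j\}}]\,P^0(\alpha_p\le j)\,P^0(\beta_q\le j).$$
The three factors depend on disjoint sets of $\eta$ variables. The first has $L^4$ norm at most $j^{-8}\|\Psi O_I^8\|_4$. By Lemma 4, the product of the other two has $L^2$ norm $O(j^6\psi(\operatorname{dist}(0,I)))$. Sum over $j$. ∎

Taking $I=[x-K,x+K]$ and $\Psi=K\sqrt{c_{(m,x)}}$ proves the first bound in Proposition 3(a).

### 4.2 A local Poincaré inequality

Let $\Pi_I$ be conditional expectation under $\nu$, given $\eta$ off the sites of $I$ and the sum of $\eta$ over them.

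**Lemma 6.** *If $I=[p,q]$ and $\Pi_IX=0$, then for bounded measurable $f$,*
$$|E_\nu[Xf]|\lesssim|I|^2\,\|X\|_I\sum_{p<y<q}\ \sum_{m,\ |x-y|\le K}\mathcal E_{(m,x)}(f)^{1/2}.$$

*Proof.* Freeze the variables off $I$; until the last step, all norms are over the sites of $I$. Put $n=|I|$, $\Pi_y=\Pi_{[y-1,y+1]}$ and $\mathcal H=\sum_{p<y<q}(1-\Pi_y)$. Then $-\mathcal H$ generates the heat bath dynamics of the heights with $h_p,h_q$ fixed.

*Spectral gap.* We use Wilson's argument [24], as in [11]. Given $s=h_{y-1}-h_{y+1}$, both $\eta_y$ and $\eta_{y+1}$ have law $\pi(a)\propto\mu(a)\mu(s-a)$. By log-concavity, this law is stochastically increasing in $s$. So the resampled height $h_y$ is stochastically increasing in each neighbor. Its mean is the average of the neighbors.

A unit change of one neighbor therefore moves its law by exactly $1/2$ in Wasserstein-1 distance. Any two allowed pairs of neighbors are joined by a shortest lattice path of allowed pairs. Hence two copies of the dynamics can be coupled so that
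$$E\sum_{p<y<q}\sin\frac{\pi(y-p)}n\,|h_y-h_y'|$$
decays at exponential rate $\lambda=1-\cos(\pi/n)\ge cn^{-2}$.

For finitely supported $u$ it follows that $\operatorname{Var}(e^{-t\mathcal H}u)\le C_ue^{-2\lambda t}$ in each sector of fixed sum. By the spectral theorem and density, $e^{-t\mathcal H}(1-\Pi_I)$ has norm at most $e^{-\lambda t}$ on $L^2$. Its norm on $L^\infty$ is at most $2$. By interpolation, $u=\int_0^\infty e^{-t\mathcal H}X\,dt$ satisfies
$$\mathcal Hu=X,\qquad\|u\|_4\lesssim n^2\|X\|_4 .$$

*Two sites.* The law $\pi$ is log-concave. Let $a_*$ be a mode and $\pi_*=\pi(a_*)$. For $a\ge a_*$ and $i\ge0$, we have $\pi(a+1+i)/\pi(a+1)\le\pi(a_*+i)/\pi_*$. Sum over $i$, and argue symmetrically to the left of the mode. This shows that the mass separated from $a_*$ by the edge $\{a,a+1\}$ is at most $\min(\pi(a),\pi(a+1))/\pi_*$.

Put $G=|f-f(a_*)|$. Telescoping from $a_*$ gives
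$$\sum_a\pi(a)G(a)^{3/2}\le\frac{3}{2\pi_*}\sum_a\min(\pi(a),\pi(a+1))\,|f(a+1)-f(a)|\,\big(G(a)^{1/2}+G(a+1)^{1/2}\big).$$
Hölder's inequality then gives $\|(1-\Pi_y)f\|_{L^{3/2}(\pi)}\lesssim\pi_*^{-1}\|\partial_yf\|_{L^{3/2}(\pi)}$.

By Markov's inequality, $\pi_*^{-1}\lesssim1+\Pi_y|\eta_y|$, which has all moments. With $w_y=w(\eta_y,\eta_{y+1})$, we obtain
$$|E[u\,(1-\Pi_y)f]|\lesssim\|u/\pi_*\|_3\,\|\partial_yf\|_{3/2}\lesssim\|u\|_4\,\|w_y^{-1/2}\partial_yf\|_2 .$$
Sum over $y$, apply Cauchy–Schwarz in the frozen variables, and use (A3). ∎

## 5. The reflection argument

Let $\tilde L$ be the mirror image of $L$, acting on $b$. Its move $(m,x)$ adds $m(x-\cdot)$ to $b$, at rate $\tilde c_{(m,x)}=c_m\big((\xi_{x+1-y})_y\big)$. This is the dynamics of $b_y=h'_{-y}$ when $h'$ evolves by $L$. In particular it preserves $\nu$ and has flux $H$.

Regard $M$ as a function of $S$. Then $LM-\tilde LM=\sum_xU_x$, where
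$$U_x=\sum_m\Big(c_{(m,x)}\big[M(S+m(\cdot-x))-M(S)\big]-\tilde c_{(m,x)}\big[M(S+m(x-\cdot))-M(S)\big]\Big).$$

For $I=[p,q]$, let $\sigma_I$ be the involution
$$(\eta_y,\xi_y)\longmapsto(\xi_{p+q+1-y},\ \eta_{p+q+1-y}),\qquad p<y\le q,$$
which fixes the other sites. Suppose $S_p=S_q$. Then $\eta$ and $\xi$ have the same sum over the sites of $I$, and $\sigma_I$ preserves this sum. It replaces $S_y$ by $S_{p+q-y}$ on $I$ and leaves $S$ unchanged elsewhere. Such a rearrangement preserves the maximum and exchanges the two kinds of moves. Thus
$$U_{p+q-x}\circ\sigma_I=-U_x\qquad\text{if }S_p=S_q\text{ and }[x-K,x+K]\subset I.\tag{12}$$

We choose $I$ by an *exploration*. Start from $[p,q]=[x-K,x+K]$.

- If $S_p>S_q$, decrease $p$ by one.
- If $S_q>S_p$, increase $q$ by one.
- If $S_p=S_q$, stop and set $I(x)=[p,q]$.

The event $\{I(x)=I\}$ depends only on the sites of $I$. The map $\sigma_I$ takes it to $\{I(p+q-x)=I\}$. The next lemma shows that near a maximum the exploration stops quickly.

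**Lemma 7.** *Let $\mathcal B_{x,n}$ be the event that the exploration reaches an interval of length $n$, and that $S\le\max_{|y-x|\le K}S_y+K$ on this interval. For $n\le\ell$,*
$$\mathbb P(\mathcal B_{x,n})\lesssim\exp(-cn^{1/5}).$$

*Proof.* The event depends on $O(n)$ sites. On these sites, the density of $P^0$ with respect to $\nu$ has $L^2$ norm at most $e^{C\delta^2n}\le C$. By Cauchy–Schwarz we may assume $\xi\sim\nu$.

Each step then adds to the higher endpoint value a fresh copy of $d=\xi_0-\eta_0$, whose law is symmetric and log-concave. The difference $S_q-S_p$ is a random walk with this step law, stopped at zero.

Call a step a *crossing* if the higher endpoint leads by $i\ge1$ and $d\le-i$. Log-concavity gives $P(d=-i\mid d\le-i)\ge P(d=-1)>0$. So each crossing stops the exploration with probability at least $c$.

Put $u=n^{1/5}$. Outside an event of probability $O(e^{-cu})$, there are at most $u$ crossings, and all increments within distance $n$ of $x$ have size at most $u$. The lower endpoint value changes only at crossings, so it falls by at most $u^2$ in total. On $\mathcal B_{x,n}$, the walk $S_q-S_p$ must then stay in $[-Cu^2,Cu^2]$ for $n-2K$ steps. This has probability $O(e^{-cn/u^4})=O(e^{-cu})$. ∎

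For $2K\le|I|\le\ell$, define a density $\Phi_I$ with respect to $P^0$. If $p<0<q$, it changes the law of $\xi_y$ to $\mu_\delta$ for $0<y\le q$. Otherwise $\Phi_I=1$. In both cases the $\xi_y$ at sites of $I$ become identically distributed. For each fixed $s<\infty$ we have $\|\Phi_I\|_s\lesssim1$ and $\|\Phi_I-1\|_s\lesssim\delta|I|$. Set
$$T_I=E^0\Big[\Phi_I\sum_xU_x1_{\{I(x)=I\}}\Big],\qquad T=\sum_{2K\le|I|\le\ell}T_I .$$

On $\{S_p=S_q\}$, the involution $\sigma_I$ preserves the measure $\Phi_I\mathbb P$, because the tilt depends only on the sum of $\xi$ over the sites of $I$. It also preserves the variables on which $\Pi_I$ conditions. By (12) it changes the sign of $\sum_xU_x1_{\{I(x)=I\}}$. Therefore
$$\Pi_IT_I=0 .$$

If $U_x\ne0$ and $I(x)=I$, then both $\mathcal A_I$ and $\mathcal B_{x,|I|}$ occur. Moreover $|U_x|\le K\sum_m(c_{(m,x)}+\tilde c_{(m,x)})$. Lemmas 5 and 7 and Hölder's inequality give
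$$\|T_I\|_I\lesssim\psi(\operatorname{dist}(0,I))\exp(-c|I|^{1/5}).$$
So the series for $T$ converges in $L^2$. Apply Lemma 6 to each $T_I$ and sum over $I$. This proves the second bound in Proposition 3(a).

The part left over is $R_1=E^0\sum_xU_x-T=E^0\Psi_1$, where
$$\Psi_1=\sum_xU_x\Big(1-\sum_{|I|\le\ell}\Phi_I1_{\{I(x)=I\}}\Big).$$
It has two contributions.

- Intervals with $p<0<q$ contribute $O(\delta^{5/2})$ in $L^2$. This follows from the bound for $T_I$, with $1-\Phi_I$ in place of $\Phi_I$.
- If the exploration has not stopped by length $\ell$ and $U_x\ne0$, then $\mathcal B_{x,\ell}\cap\mathcal N_x$ occurs. By Hölder's inequality these terms contribute $O(\ell\exp(-c\ell^{1/5}))$.

We have shown that
$$Lg^0=T+R_1+E^0\tilde LM,\qquad\|R_1\|_2\lesssim\delta^{5/2}.\tag{13}$$
Also $\|\Psi_1\|_4\le\ell^C$. The function $\Psi_1$ is quasi-local, since on $\mathcal G_n$ it is determined by the coordinates in $[-n-2\ell,n+2\ell]$.

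## 6. The remainder

### 6.1 The two-density measure

The measure $P^0$ fails to be invariant for $\tilde L$ only near its discontinuity. The following computation generalizes the one in [4].

Let $d=\sum_m(\tilde c^\dagger_{(m,K)}-\tilde c_{(m,K)})$ and $d_x=d\circ\tau_x$. Then $d$ is a centered function of $\xi_1,\dots,\xi_{2K}$. Invariance of $\nu$ gives
$$\sum_xE_\nu[d_x\mid\xi_i,\dots,\xi_n]=0\qquad(i=1,2).$$
Subtract these two identities for large $n$. The terms with $x\ge1$ cancel, and we get
$$d_1=u\circ\tau_1-u,\qquad u=\sum_{x\le0}E_\nu[d_x\mid\xi_1,\xi_2,\dots].$$
The function $u$ is local, so the sum of $\tilde c_e^\dagger-\tilde c_e$ over moves telescopes.

Let $m_e$ be the change of $b_0$ under the mirror move $e$. The reversed rate with respect to $P^0$ is $\tilde c_e^\dagger\exp(-2\delta m_e)$. Hence, for local $X(\xi)$,
$$E^0\tilde LX=E^0[\omega_0X],\qquad\omega_0=\sum_e\tilde c_e^\dagger\big(\exp(-2\delta m_e)-1\big)+\text{constant}.$$
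The constant comes from the two distant ends of the telescoping sum, which are independent of $X$. Taking $X=1$ shows that $E^0\omega_0=0$. Put
$$\omega=\omega_0+|V|\Big(\frac{dP^\varsigma}{dP^0}-1\Big).$$
This is a centered function of $(\xi_y)_{-k<y\le k}$, and $\|\omega\|_s\lesssim\delta$ for each fixed $s<\infty$.

Define
$$J(\theta)=H(\rho_\theta)-H(\rho)-V(\rho_\theta-\rho)=\tfrac12\chi^2H''(\rho)\theta^2+O(\theta^3).$$
We have $E^0\tilde Lb_{-k}=H(\rho_\delta)$ and $E^0\tilde Lb_k=H(\rho_{-\delta})$. Using $M=b_{-k}+F$ and (2), we find
$$E^0\tilde LM+|V|(g^\varsigma-g^0)-\gamma=J(\delta)+E^0[\omega F],\tag{14}$$
$$E^0[\omega(b_k-b_{-k})]=J(-\delta)-J(\delta)=O(\delta^3).\tag{15}$$
The cancellation in (15) is where the choice $V=H'(\rho)$ enters.

For $a\in\mathbb Z$ put
$$B_a=b_{a+k}-b_{a-k},\qquad D_a=\max_{y\ge a+k}S_y-\max_{y\le a-k}S_y,\qquad\Gamma_a=B_a-D_a .$$
Then $D_a$ is nonincreasing in $a$. Also $\Gamma_a$ does not depend on the $\xi_y$ with $a-k<y\le a+k$.

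Unless the maximum is attained inside $I=[-k,k]$, we have $F=h_{-k}+\alpha_{-k}+(B_0-\Gamma_0)_+$. The error in this formula is always at most $O_I1_{\mathcal A_I}$. By Lemma 5,
$$E^0[\omega F]=E^0\kappa(\Gamma_0)+R_2,\qquad\kappa(i)=E^0[\omega(B_0-i)_+],\qquad\|R_2\|_2\lesssim\delta^{5/2}.$$
Here $R_2=E^0\Psi_2$ with $\Psi_2$ quasi-local and $\|\Psi_2\|_4\lesssim1$. The variable $B_0$ has exponential tails. For $i<0$ we use $(B_0-i)_+=B_0-i+(i-B_0)_+$ and (15). This gives, for all $i$,
$$|\kappa(i)|\lesssim\delta e^{-c|i|}+\delta^3.\tag{16}$$

By (13) and (14), the identity of Proposition 3 holds with $R=J(\delta)+E^0\kappa(\Gamma_0)+R_1+R_2$. Averaging over translates gives
$$\bar R=J(\delta)+R_3+\bar R_1+\bar R_2,\qquad R_3=\frac1\ell\sum_{a=1}^\ell E^a\kappa(\Gamma_a).\tag{17}$$

### 6.2 Near ties

The next lemma bounds how often the left and right maxima nearly tie. Fix an integer $z$ such that a sum of $2k$ independent $\mu$-variables exceeds $z$ with probability strictly between $0$ and $1$.

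**Lemma 8.** *For every $i\in\mathbb Z$ and almost every $\eta$,*
$$\frac1\ell\sum_{a=1}^\ell P^a(\Gamma_a=i)\lesssim\delta\,P^{-k}(D_\ell\le z-i)^{1/2}.$$
*The same holds conditionally on the $\xi_y$ with $y\notin(-k,\ell+k]$.*

*Proof.* Work under $P^{-k}$. Let
$$\Lambda_a=\frac{dP^{a-k}}{dP^{-k}},\qquad\zeta_a=1_{\{B_a>z\}}-P^{-k}(B_a>z).$$
Then $P^a(\Gamma_a=i)=E^{-k}[\Lambda_a1_{\{\Gamma_a=i\}}]$, and $E^{-k}\Lambda_a^2\le e^{C\delta^2\ell}\le C$.

Condition on $\xi$ off $(a-k,a+k]$, which fixes $\Lambda_a$ and $\Gamma_a$. The conditional mean of $\zeta_a1_{\{D_a>z-i\}}$ is the covariance of $1_{\{B_a>z\}}$ and $1_{\{B_a>z-i+\Gamma_a\}}$. This is always nonnegative, and it is at least $c$ when $\Gamma_a=i$. Since $\zeta_a$ is centered,
$$\sum_{a=1}^\ell P^a(\Gamma_a=i)\le-C\,E^{-k}\sum_{a=1}^\ell\Lambda_a\zeta_a1_{\{D_a\le z-i\}} .$$

The indices with $D_a\le z-i$ form a terminal segment of $\{1,\dots,\ell\}$, which is empty unless $D_\ell\le z-i$. Along each residue class modulo $2k$, the variables $\Lambda_a\zeta_a$ are martingale differences. By Doob's inequality, $\max_n|\sum_{a=n}^\ell\Lambda_a\zeta_a|$ has $L^2$ norm $O(\sqrt\ell)$. Cauchy–Schwarz completes the proof. Only the randomness of $\xi$ in $(-k,\ell+k]$ was used. ∎

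### 6.3 Proof of Proposition 3(b)

The laws $P^a$, $0\le a\le\ell$, agree off $(-k,\ell+k]$. Hence $R_3=E^0\Psi_3$, where
$$\Psi_3=\frac1\ell\sum_{a=1}^\ell E^a\big[\kappa(\Gamma_a)\,\big|\,\xi_y,\ y\notin(-k,\ell+k]\big].$$
By (16) and Lemma 8, $|\Psi_3|\lesssim\delta^2$. The function $\Psi_3$ depends on the coordinates off $(-k,\ell+k]$ only through $\alpha_{-k}$ and $\beta_{\ell+k}$. So it is quasi-local, by the argument for (1).

Now (17) gives $\|\bar R\|_2\lesssim\delta^2$. By (4), $\|R_3\|_*\lesssim\delta$ and $\|R_1\|_*+\|R_2\|_*\lesssim\delta^{3/2}\sqrt{\log\ell}$. Thus $\|\bar R\|_*\lesssim\delta$. ∎

### 6.4 Proof of Proposition 3(c)

A high bump in $h$ pushes the maximizer to the right of $\ell$. This suppresses $R_3$ and leaves $J(\delta)$.

Take $\varphi(u)=\min(1,(u-A)_+)$, with $A$ a large constant. By the central limit theorem, $E_\nu f$ has a positive limit as $\ell\to\infty$. Let $\nu_f=f\nu/E_\nu f$. On $\{f>0\}$,
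$$D_\ell\ge S_{3\ell}-S_{2\ell}-\alpha_{2\ell}\ge A/\delta-X,\qquad X=|b_{3\ell}-b_{2\ell}-\rho\ell|+\alpha_{2\ell}.$$

Under $\nu\otimes P^{-k}$, the variable $X$ is independent of $f$. Its mean is $O(1/\delta)$, by (1) and Doob's inequality. So for each fixed $i$ and large $\ell$,
$$(\nu_f\otimes P^{-k})(D_\ell\le z-i)\le C/A .$$
Lemma 8, (16), Jensen's inequality and dominated convergence in $i$ give $E_{\nu_f}|R_3|\le\delta^2(CA^{-1/2}+o(1))$, with $C$ independent of $A$. By (17),
$$\limsup_{\ell\to\infty}\Big|\delta^{-2}E_{\nu_f}\bar R-\tfrac12\chi^2H''(\rho)\Big|\le CA^{-1/2}.$$
If $H''(\rho)\ne0$, choosing $A$ large proves (c). This completes the proofs of Proposition 3, Theorem 1 and Corollary 2. ∎
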